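# Two-Point Shortest Path Queries in a Polygonal Domain: Logarithmic Time and a Tight Space Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $\varepsilon>0$, a polygonal domain with $n$ vertices can be stored in $O(n^{4+\varepsilon})$ space so that the geodesic distance between two query points is found in $O(\log n)$ time. The best previous bounds, due to de Berg, Miltzow, and Staals, are $O(n^{10+\varepsilon})$ space for this query time and $O(n^{9+\varepsilon})$ space for query time $O(\log^2 n)$.

We also prove the first super-quadratic lower bound for the problem. It holds for algebraic search trees, a model that contains our structure as well as multi-level cutting trees and partition trees. Such a tree needs $n^{4-o(1)}$ nodes if its degree and query cost are $n^{o(1)}$. In this model the space exponent is therefore exactly 4. Our upper bound concerns space and query time only: we do not bound the preprocessing time.

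## 1 Introduction

Let $P$ be a polygon with holes that has $n$ vertices. For $s,t\in P$, let $d(s,t)$ be the length of a shortest path from $s$ to $t$ inside $P$. The *two-point shortest path problem* asks for a data structure that returns $d(s,t)$ for any query pair. All structures discussed here can also report a shortest path, in time linear in its number of edges.

**Motivation.** Without holes, the problem has been understood since 1989, when Guibas and Hershberger [9] achieved linear space and logarithmic query time. With holes, the exponents in the known upper and lower bounds are 9 and 2. De Berg, Miltzow, and Staals [4] ask how far the space can be reduced while queries remain polylogarithmic, and whether there is a super-quadratic lower bound. We address both questions.

### 1.1 Related work

If $s$ is fixed, the shortest path map of $s$ answers queries in $O(\log n)$ time with linear space [12]. Table 1 lists the results for two query points. The structure of Chiang and Mitchell [6] subdivides $P$ into cells on which the shortest path map does not change. De Berg et al. [4] instead build cutting trees on the regions of the shortest path maps of all vertices. Wang [18] recently improved the case in which one point lies on $\partial P$, but not the general case.

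| Year | Paper | Space | Query | Comments |
|---|---|---|---|---|
| 1989 | [9] | $n$ | $\log n$ | no holes |
| 1999 | [6] | $n^{11}$ | $\log n$ | |
| 1999 | [6] | $n^{10}\log n$ | $\log^2 n$ | |
| 2008 | [10] | $n^2$ | $h\log n$ | $h$ holes |
| 2012 | [3] | about $n^5$ | $\log n$ | $s,t\in\partial P$ |
| 2023 | [4] | $n^{10+\varepsilon}$ | $\log n$ | |
| 2023 | [4] | $n^{9+\varepsilon}$ | $\log^2 n$ | |
| 2023 | [4] | $n^{4+\varepsilon}$ | $\log n$ | $s,t\in\partial P$ |
| 2026 | [18] | $n^6$ | $\log n$ | $s\in\partial P$ |
| 2026 | [18] | $n^5\log n$ | $\log^2 n$ | $s\in\partial P$ |
| | Theorem 1 | $n^{4+\varepsilon}$ | $\log n$ | |

*Table 1: Exact two-point queries. All bounds are asymptotic.*

The only previous lower bound is $\Omega(n^2)$. It is conditional on a conjecture about Hopcroft's problem [4].

### 1.2 Results

We work on the real RAM, with the usual assumption that constant-degree algebraic operations take constant time.

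**Theorem 1 (Main Theorem).** *For every constant $\varepsilon>0$, every polygonal domain with $n$ vertices has a data structure of size $O(n^{4+\varepsilon})$ that answers two-point shortest path queries in $O(\log n)$ time.*

The next theorem improves the trade-off of [4] over its whole range.

**Theorem 2.** *For every constant $\varepsilon>0$ and every $1\le \ell\le n$, there is a structure of size $O(n^{4+\varepsilon}/\ell)$ with query time $O(\ell\log n)$.*

To state the lower bound, view a query as a point $q=(s,t)\in\mathbb R^4$. A statement holds for *generic* queries if it holds outside the zero set of some nonzero polynomial.

An *algebraic search tree of degree $D$* is a rooted tree of the following kind.

- Every leaf is labelled with a vertex of $P$.
- Every internal node has a nonzero polynomial $f$ on $\mathbb R^4$ of degree at most $D$. It assigns a subset of its children to each connected component of $\{f\neq0\}$.
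- A query starts at the root. From each node that it reaches, it proceeds to all children assigned to its component.
- A generic query whose points do not see each other reaches a leaf whose label lies on a shortest path.

The *size* of the tree is its number of nodes. Its *cost* is the largest number of nodes reached by such a query. All work inside a node is free, and so is computing the distance via a reported vertex.

**Theorem 3.** *For all $n$, $D\geq1$ and $1\le Q\le\sqrt n/3$, there is a polygonal domain with $O(n)$ vertices for which every algebraic search tree of degree $D$ and cost $Q$ has size $\Omega\big(n^4/(D^2Q^7)\big)$.*

The structure of Theorem 1 is an algebraic search tree of degree $O(n^\varepsilon)$, cost $O(1)$, and size $O(n^{4+\varepsilon})$. The two exponents therefore match.

### 1.3 Discussion

**Limitations.** The proof of Theorem 1 uses the minimax theorem and a compactness argument. It shows that the structure exists, but gives no useful bound on the time to find it. The constants depend very badly on $\varepsilon$. Theorem 3 is unconditional, but applies only to its model. It does not cover hashing, address arithmetic, or unrestricted sharing of substructures.

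**Sources of ideas.** We follow [4] in recursing on regions of shortest path maps. Planarity of additively weighted Voronoi diagrams also drives distance oracles for planar graphs [8]. We use polynomial partitions [11] of constant degree as in [15], an entropy increment as in Tao's proof of the regularity lemma [17], and the combination of duality and sampling from [2]. Lines that contain many grid points are a standard source of range searching lower bounds; see Erickson [7], whose partition graphs are related to our model.

### 1.4 Organization

Section 2 outlines the proofs. Section 3 reduces the problem to a splitting lemma, and Section 4 collects tools. Section 5 contains the geometry behind the splitting lemma, and Section 6 proves it. Sections 7, 8, and 9 prove Theorems 1, 2, and 3.

## 2 Proof Overview

**Items.** The shortest path maps of all vertices have $O(n^2)$ regions in total. We build a search tree whose size is nearly quadratic in the number of these items, although the queries form a four-dimensional space.

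**Two kinds of queries.** After a few tests, either the direction in which the shortest path leaves $s$ or reaches $t$ is roughly known, or both are still unpredictable. In the first case we keep only the items near a known line. A cutting of the dual plane provides $O(k^2)$ such subsets, each a factor $k$ smaller. This is a quadratic recursion.

In the second case, many paths in different directions compete. We show that $s$ then essentially determines $t$, and that each item is needed only along something like a curve in the plane of $s$. A partition of that plane into $r^2$ cells leaves about a $1/r$ fraction of the items in each cell. This recursion is quadratic as well.

**Cores.** If items were needed in many more cells than a curve can cross, we could extract a distribution on queries that we call a *core*. In a core, the cell of $s$ is independent of the item, and no bounded set of tests predicts the direction of the path. Planarity rules this out.

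**From distributions to all queries.** These arguments handle a constant fraction of any distribution on queries. Two applications of the minimax theorem turn them into a structure in which every query enters only $O(1)$ subproblems. The recursion has constant depth, so a query takes $O(\log n)$ time.

**The lower bound.** Two walls with narrow channels can act as a pair of lenses. A shortest path query then finds the point of an $n\times n$ grid that is vertically closest to a query line. About $n^4$ lines contain many grid points, and one node of a search tree can account for only few of them.

## 3 Decomposing the distance computation

Fix constants $0<\eta\le1/100$ and $0<\delta\le1/5$, and assume that $n$ is large in terms of both. Put
$$a=2+20\eta,\qquad r=\lceil n^\delta\rceil .$$
A *test* is a nonzero polynomial on $\mathbb R^4$ whose degree is bounded by a constant that depends only on $\eta$. Its outcome is its sign.

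**Direct visibility.** With $O(n^2)$ space we can decide in $O(\log n)$ time whether $s$ sees $t$ [4, 14]. From now on we assume that it does not. We store the shortest path map $\mathit{SPM}(w)$ of every vertex $w$, so we can evaluate $d(s,w)+d(w,t)$ in $O(\log n)$ time. It suffices to produce $O(1)$ vertices, one of which lies on a shortest path.

**Routes and pieces.** We use the augmented shortest path maps of [4]. The map $\mathit{SPM}(w)$ has $O(n)$ regions. Each region has an *apex*, the first vertex on the way to $w$, which may be $w$ itself. The region is star-shaped around its apex. It is bounded by two segments from the apex and by one further segment or hyperbolic arc. Its *wedge* is the open cone spanned by the first two segments. We may assume that the angle of this cone is less than $\pi$.

A *route* is a pair $b=(u,v)$ of vertices, called its first and last vertex. Define
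$$F_b(s,t)=\|su\|+d(u,v)+\|vt\|\qquad\text{for all }(s,t)\in\mathbb R^4 .$$
The *$s$-pieces* of $b$ are the regions of $\mathit{SPM}(v)$ with apex $u$. Its *$t$-pieces* are the regions of $\mathit{SPM}(u)$ with apex $v$. We use three facts.

- There are $O(n^2)$ pieces in total, and $O(n)$ per route.
- The $s$-pieces of a route have disjoint wedges, and so do its $t$-pieces.
- If $s$ lies in an $s$-piece of $b$ and $t$ in a $t$-piece of $b$, then $F_b(s,t)\ge d(s,t)$.

For a generic query $q$, all values $F_b(q)$ are distinct. Hence the first and last vertex of a shortest path form a unique route $b(q)$. The point $s$ lies in the interior of an $s$-piece $R(q)$ of this route, and $t$ lies in the interior of a $t$-piece $W(q)$. The *triple* $(b(q),R(q),W(q))$ is constant near $q$. We treat only generic queries until Section 7.

**Lemma 4.** *For two shortest paths, it cannot happen that their first segments cross properly and their last segments cross properly.*

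*Proof.* Both paths would visit the two crossing points in the same order, so their subpaths between these points have equal length. Exchanging the subpaths gives a shortest path that bends at the first crossing. This point is not a vertex, and two segments of $P$ cross there properly, so it is interior to $P$. The path can then be shortened, a contradiction. ∎

**Instances.** We recurse on two kinds of sets.

- A *piece instance* $I$ is a set of pieces. The *items* of a query $q$ are $R(q)$ and $W(q)$, and $I$ *holds* $q$ if it contains both. The instance is *heavy* if every route that has a piece in $I$ has more than $r^2$ pieces in $I$.
- A *route instance* $I$ is a set of routes. The only item of $q$ is $b(q)$. Here $I$ *holds* $q$ if $b(q)\in I$ and $F_{b(q)}(q)<F_b(q)$ for all other $b\in I$. The instance is *large* if $|I|>r^2$.

In both cases, if $I$ holds $q$, then so does every subset of $I$ that contains the items of $q$.

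**Lemma 5 (Splitting lemma).** *Let $I$ be a heavy piece instance or a large route instance, and let $N=|I|$. There are at most $r^4$ tests, and subsets $I_1,I_2,\ldots\subseteq I$ with*
$$|I_j|\le N/n^{\Omega(1)}\qquad\text{and}\qquad\sum_j|I_j|^a\le N^a,$$
*that have the following property. We can assign $O(1)$ of the subsets and $O(1)$ vertices to each sign vector of the tests so that, for every generic query held by $I$, an assigned subset holds the query or an assigned vertex lies on its shortest path.*

Sections 4 to 6 prove this lemma for a fixed instance $I$.

## 4 Cuttings, partitions, and sampling

We use the following known results.

- **Decompositions [5].** For $m$ polynomials of bounded degree, $\mathbb R^4$ can be partitioned into $m^{O(1)}$ sign-invariant cells whose complexity depends only on the degree. Point location takes $O(\log m)$ time and $m^{O(1)}$ space. The exponents are absolute constants. After a cylindrical decomposition of each cell $\Delta$, we may assume that all fibres $\{t:(s,t)\in\Delta\}$ are connected. The polynomials have $O(m^4)$ sign vectors [13].
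- **Sampling [13, 16].** Given a distribution on a range space of VC-dimension $d$, some multiset of size $O(d/c^2)$ estimates the probability of every range to within $c$. In particular it meets every range of probability greater than $c$. Semialgebraic families of constant complexity have constant VC-dimension.
- **Cuttings [1, 4, 13].** For weighted lines, the plane can be cut into $O(k^2)$ possibly unbounded triangles whose interiors are each crossed by at most a $1/k$ fraction of the weight. The same holds for the boundaries of regions of constant complexity, with cells of constant complexity in place of triangles.
- **Polynomial partitions [11].** There is an absolute constant $C_0$ such that, for every finitely supported distribution in the plane and every $B$, some nonzero $f$ of degree at most $C_0\sqrt B$ leaves probability at most $1/B$ in each component of $\{f\ne0\}$. There are $O(B)$ components, and a curve of constant degree meets $O(\sqrt B)$ of them.

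### 4.1 Blocks

The dual of a point $p=(p_x,p_y)$ is the line $p^*\colon y=p_xx-p_y$. The $x$-coordinate of $p^*\cap p'^*$ is the slope of the line $pp'$.

Let $k$ be a parameter, to be fixed in Section 6. Weight each vertex $u$ by the number of items of $I$ whose route has first vertex $u$, and take a cutting of the weighted lines $u^*$. Its open triangles and open edges are the *$s$-blocks*. Define *$t$-blocks* in the same way from the last vertices. There are $O(k^2)$ blocks.

An $s$-block *catches* a query with route $(u,v)$ if $u^*$ meets it, and a $t$-block catches the query if $v^*$ meets it. With each $s$-block we associate the set of items whose line $u^*$ meets the block without containing it. This set has at most $N/k$ items. We also associate with it the vertex, if there is one, whose dual contains the block. We treat $t$-blocks likewise. So if a block catches a query held by $I$, then its set holds the query or its vertex lies on the shortest path.

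**Lemma 6.** *Let $c_0,\dots,c_m$ be blocks of one cutting, and let $S$ be the set of points whose duals meet them in this order from left to right. Say that a vertex $u$ has position $i\in\{1,\dots,m\}$ if $c_0,\dots,c_{i-1}$ lie strictly below $u^*$ and $c_i,\dots,c_m$ lie strictly above it. Then every vertex with a position lies strictly to the left of every $s\in S$, and the slope of $su$ increases strictly with the position. If "below" and "above" are exchanged, the same holds with "right" in place of "left".*

*Proof.* The line $s^*$ passes from below $u^*$ to above it between $c_{i-1}$ and $c_i$. So $s^*$ has the larger slope, which means $s_x>u_x$. The $x$-coordinate of the crossing is the slope of $su$. ∎

### 4.2 Finite sets of queries

Queries are in *general position* if their coordinates are algebraically independent over the field generated by the coordinates of $P$ and of the two cuttings. Fix a finite set $\mathcal Q$ of queries in general position that are held by $I$. No bound below depends on $|\mathcal Q|$. We pass to all queries at the end of Section 6.

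**Lemma 7.** *Let $c>0$ be a constant. Consider a family of subsets of $\mathcal Q$ in which membership in each subset is determined by the triple of the query and the signs of at most $n$ tests. Suppose that every distribution on $\mathcal Q$ gives probability at least $c$ to some subset of the family. Then there are $L=O(\log n)$ subsets, with repetitions, such that every query lies in at least $cL/2$ of them.*

*Proof.* By the minimax theorem, there is a distribution on the subsets under which each query is contained in the random subset with probability at least $c$. Regard the subsets as points and the queries as ranges. Any $m$ subsets produce at most $n^{O(1)}m^4$ membership patterns, so the VC-dimension is $O(\log n)$. Take a sample that is accurate to within $c/2$. ∎

**Partition trees.** Let $B$ be a large constant, and let $h$ be the least integer with $B^h\ge r^2$. A *partition tree* has depth $h$ and partitions $\mathcal Q$ according to $s$. Each node has a polynomial $f$ in $s$ of degree at most $C_0\sqrt B$. The node has one child for each component of $\{f\neq0\}$, and one *singleton* child for each of its queries with $f(s)=0$. Singletons are repeated down to depth $h$.

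By general position, $f$ vanishes at $O(B)$ of the queries. After enlarging $C_0$, a node thus has at most $C_0B$ children. If $B$ is large in terms of $\eta$, the tree has at most $r^{2+\eta}$ nodes, and $O(r^{2+\eta})$ tests determine the leaf of a query. For every distribution on $\mathcal Q$, repeated polynomial partitioning gives a tree in which each non-singleton leaf has probability at most $r^{-2}$.

## 5 Cores

Let $X$ be one item of the query: $X=R$ or $X=W$ in a piece instance, and $X=b$ in a route instance. An *$M$-core* for $X$ is a distribution on $\mathcal Q$, together with an *index* $i\in\{1,\dots,100\}$ that is a function of the route, such that the following four conditions hold.

**(C1) Order.** There are sets $S$ and $T$, of complexity bounded by an absolute constant, that contain all points $s$ and all points $t$ of the support, respectively. After suitable reflections of the coordinate axes, every first vertex $u$ of the support lies strictly to the right of every $s\in S$, and the slope of $su$ increases strictly with the index. The same holds for the last vertices and $T$. The reflections may differ between the two ends.

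**(C2) Independence.** For some polynomial $f$ of degree at most $C_0\sqrt B$, there is a set $\Omega$ of at least $M\sqrt B$ components of $\{f\ne0\}$ such that the component $\omega$ containing $s$ is uniform on $\Omega$ and independent of $X$.

**(C3) Many items.** If $X=b$, then each route has probability at most $1/M$. If $X$ is a piece, then each fixed point lies in the wedge of $X$ with probability at most $1/M$.

**(C4) Unpredictability.** Let $\sigma$ be the sign vector of any $M$ polynomials of degree at most $M$. Then $(\omega,\sigma,i)$ is within total variation distance $1/M$ of $(\omega,\sigma,i_0)$, where $i_0$ is uniform and independent.

We show that cores do not exist once $M$ exceeds an absolute constant. In this section all hidden constants are absolute. In particular, they do not depend on $B$. By (C2), a fixed curve of constant degree meets $\omega$ with probability $O(1/M)$, and each single query has probability at most $1/M$.

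**Lemma 8.** *For large $M$, there is no $M$-core for $R$.*

*Proof.* The wedge of any piece $R$ in the support meets every component in $\Omega$. Its boundary meets only an $O(1/M)$ fraction of them, so the wedge contains all the others. Pick one point in each component. By averaging, one of these points lies in the wedge of $R$ with probability $1-O(1/M)$. This contradicts (C3). ∎

**Lemma 9.** *For large $M$, there is no $M$-core for $W$.*

*Proof.* Draw $q$ and $q'$ independently, and mark the data of $q'$ with primes. The event $q=q'$ has probability at most $1/M$, and we absorb it in the error terms. By (C4) every index $j$ occurs, so we can fix a route $(u_j,v_j)$ with index $j$.

Let $\varphi_j$ be $+$ or $-$ according as $s'$ lies above or below the line $su_j$. Define $\psi_j$ in the same way from $t'$ and the line $tv_j$. By (C1), each of the sequences $\varphi$ and $\psi$ changes sign at most once. Exchanging $q$ and $q'$ negates both sequences.

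When one of the two queries is fixed, $(\varphi,\psi)$ is determined by 200 linear tests on the other. Apply (C4) first to $q'$ and then to $q$. It follows that $(i,i',\varphi,\psi)$ is within distance $2/M$ of $(i_0,i_0',\varphi,\psi)$, where $i_0$ and $i_0'$ are uniform and independent of each other and of $(\varphi,\psi)$.

*The two sequences are almost opposite.* Suppose that $\varphi$ and $\psi$ both equal $-$ on $\{j-1,\dots,j+2\}$, and that $(i,i')=(j,j+1)$. By (C1), $s'$ lies below the line $su$ and $u'$ lies above it. Likewise, $s$ lies above the line $s'u'$ and $u$ lies below it. So the first segments cross properly. The same argument applies to the last segments, which contradicts Lemma 4. Symmetrically, $(i,i')=(j+1,j)$ is impossible if both sequences equal $+$ on this window.

For uniform independent indices, the forbidden pair has probability $10^{-4}$. Hence the probability that $\varphi$ and $\psi$ are constant and equal on some four consecutive indices is $O(1/M)$.

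Assume that there is no such window. The indices form at most three intervals on which both sequences are constant, so $\varphi_j=\psi_j$ for at most nine values of $j$. Discard these values, the values 1 and 100, and the at most two values with $\psi_{j-1}\ne\psi_{j+1}$. If $i$ is one of the at least 87 remaining values, then $t'$ lies on side $\psi_i=-\varphi_i$ of the line $tv$. So this happens with probability at least $0.87-O(1/M)$.

*Guessing $\varphi_i$.* Unless $t'$ lies in the wedge of $W$, the side of the line $tv$ on which it lies is determined by $W$ and $t'$. By (C3), we can therefore guess $\varphi_i$ from $(W,q')$ with error probability at most $0.13+O(1/M)$.

No such guess exists. For fixed $j$ and $q'$, let $\rho_j(q')$ be the probability of the less likely value of $\varphi_j$. The sign $\varphi_j$ compares the slopes of $su_j$ and $s'u_j$, which are independent and identically distributed. Hence $\mathbb E\,\rho_j\ge\frac14-O(1/M)$.

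Moreover, as a function of $s$, the sign $\varphi_j$ is constant on every component that the line $s'u_j$ misses. Conditioning on $W$ fixes $i$ and, by (C2), does not change the distribution of $\omega$. Given $(W,q')$, each value of $\varphi_i$ thus has probability at least $\rho_i(q')-O(1/M)$. Since $q'$ is independent of $W$, every guess fails with probability at least $\frac14-O(1/M)$. This is a contradiction. ∎

**Lemma 10.** *For large $M$, there is no $M$-core for $b$.*

*Proof.* Let $\pi$ be the distribution of the route. We first choose a reference set $G$ of routes from the support of $\pi$.

*Cells.* For any such set $G$, decompose $\mathbb R^2\times T$ into cells $\Delta$ with connected fibres, so that on each cell one route $m_\Delta\in G$ attains $\min_{m\in G}F_m$. The complexity of a cell does not depend on $G$. Define
$$Z(\Delta,b)=\{s:\ F_b(s,t)<F_{m_\Delta}(s,t)\text{ for some }t\text{ with }(s,t)\in\Delta\}.$$
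A route is described by five real numbers, and the sets $\{b: s\in Z(\Delta,b)\}$ belong to a fixed semialgebraic family. So we can choose $G$ of constant size that meets every set in this family of $\pi$-measure greater than $1/200$. The resulting decomposition has $O(1)$ cells.

Fix a point $s_\omega$ in each $\omega\in\Omega$, and put
$$U(\Delta,\omega)=\{b: s_\omega\in Z(\Delta,b)\}.$$
This set contains no route of $G$, so its $\pi$-measure is at most $1/200$.

Let $\Delta(q)$ be the cell containing $q$. If $b(q)\notin G$, then $s\in Z(\Delta(q),b(q))$, because $I$ holds $q$. For each $b$, the boundaries of the $O(1)$ sets $Z(\Delta,b)$ lie on a curve of constant degree. Therefore (C2) and (C3) give
$$\Pr[\,b(q)\notin U(\Delta(q),\omega)\,]=O(1/M)\le 1/200 .$$

*Four interleaved routes.* Draw $\omega$. Then draw two cells $\Delta,\Delta'$ independently from the distribution of $\Delta(q)$ given $\omega$. Finally, draw 30 queries independently given $(\omega,\Delta)$, and 30 given $(\omega,\Delta')$.

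Each of these 60 queries has the distribution of the core. Given $\omega$, its route has distribution $\pi$ and is independent of the other cell. So, with probability at least $1-60/100$, every one of the routes lies in the set $U$ of its own cell and not in that of the other cell.

Split the indices into four consecutive quarters. By (C4), a given quarter has conditional probability at least $1/8$ given $(\omega,\Delta)$, except with probability $8/M$. Hence the first 30 queries include quarters 1 and 3, and the last 30 include quarters 2 and 4, except with probability $4(7/8)^{30}+32/M<0.1$.

We obtain $\omega,\Delta,\Delta'$ and routes $b_1,\dots,b_4$ of increasing index such that
$$b_1,b_3\in U(\Delta,\omega)\setminus U(\Delta',\omega),\qquad b_2,b_4\in U(\Delta',\omega)\setminus U(\Delta,\omega).$$

*Planarity.* Fix $s=s_\omega$ and regard each $F_b$ as a function of $t$. The fibres $E,E'\subseteq T$ of $\Delta,\Delta'$ are disjoint and connected. The function $e=\min_{m\in G}F_m$ is 1-Lipschitz. Choose $t_1,t_3\in E$ and $t_2,t_4\in E'$ with $F_{b_j}(t_j)<e(t_j)$. Let $g_j$ be the segment from the last vertex $v_j$ of $b_j$ to $t_j$.

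The function $F_{b_j}$ grows at unit speed along $g_j$, so $F_{b_j}<e$ on all of $g_j$. Hence $g_1$ and $g_3$ avoid $E'$, while $g_2$ and $g_4$ avoid $E$.

Suppose that $g_j$ and $g_l$ meet at a point $y$, where $j$ and $l$ have different parity. We may assume that $F_{b_j}(y)\le F_{b_l}(y)$. Then
$$F_{b_j}(t_l)\le F_{b_j}(y)+\|yt_l\|\le F_{b_l}(t_l)<e(t_l),$$
so $b_j$ belongs to both sets $U$, which is false. Thus $g_1\cup E\cup g_3$ and $g_2\cup E'\cup g_4$ are disjoint. They contain disjoint paths from $v_1$ to $v_3$ and from $v_2$ to $v_4$.

Let $\Gamma$ consist of the downward ray from $v_1$, the polyline $v_1v_2v_3v_4$, and the upward ray from $v_4$. By (C1), $\Gamma$ lies to the right of every $t\in T$, and the slope of the line from $t$ to a point moving along $\Gamma$ increases strictly. So $\Gamma$ is simple, and all of $T$ lies on one side of it. The segments $g_j$ lie on that side too, except for their endpoints $v_j$. On one side of a simple curve, two disjoint paths cannot join interleaved pairs of its points. This is a contradiction. ∎

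## 6 Splitting an instance

Fix an absolute constant $M$ for which Lemmas 8 to 10 hold. Choose the remaining parameters in the following order. The constant $B$ is large in terms of $\eta$ and $M$. Next,
$$J=\lceil 2M^2(40/\eta+C_0B)\rceil,\qquad K=100^J,\qquad \kappa=16K^2,\qquad c_0=\frac{K}{32\kappa^2},$$
and $k=\lfloor r^{\eta/(4K+5)}\rfloor$. We allow tests of degree at least $M$. Entropies are measured in bits.

### 6.1 Serving a distribution

Fix an arbitrary partition tree. A *filter* consists of three things:

- $O(r^3\log n)$ tests, which determine the leaf of a query;
- at most $2\kappa+2$ blocks for each sign vector;
- a list of items for each leaf, of total length at most $Nr^{1+6\eta}$.

The filter *serves* a query if one of the blocks for its sign vector catches it, or if the list of its leaf contains its items.

**Lemma 11.** *For every distribution $\mu$ on $\mathcal Q$, some filter serves a query drawn from $\mu$ with probability at least $c_0/2$.*

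*Proof.* **Choosing the tests.** Start with the tests that determine the leaf. Add $O(k^2)$ linear tests that determine the sequence of $s$-blocks met by $s^*$ and the sequence of $t$-blocks met by $t^*$. Write $\gamma$ for the current sign vector.

As long as some $r^3$ further tests reduce the conditional entropy $H(b\mid\gamma)$ by at least $c_0$, add them. Since $H(b)\le2\log n$, this stops after $O(\log n)$ steps. Afterwards, the sign vector $\sigma$ of any $r^3$ tests satisfies
$$H(b\mid\gamma)-H(b\mid\gamma,\sigma)<c_0. \tag{1}$$

**Choosing the blocks.** Fix $\gamma$. The point $s^*\cap u^*$ lies in one of the blocks along $s^*$, so we get a conditional distribution on this sequence of blocks. Choose at most $\kappa+1$ blocks of the sequence as *separators*. Include the first and the last block, and ensure that the blocks strictly between two consecutive separators have total probability at most $1/\kappa$. Choose separators along $t^*$ in the same way. The separators are the blocks of the filter for $\gamma$.

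If they catch the query with probability at least $1/4$, we are done. Assume that they do not. Call $\gamma$ *open* if, given $\gamma$, the query is uncaught with probability at least $1/2$. The open sign vectors have total probability at least $1/2$.

**Parts and labels.** Fix an open $\gamma$ and consider an uncaught query. The line $u^*$ crosses $s^*$ between two consecutive separators, which defines a *row*. It misses all separators, so the earlier ones lie on one side of it and the later ones on the other. In the same way, $v^*$ defines a *column* and a side. These data depend only on $\gamma$ and the route.

One of the four combinations of sides has conditional probability at least $1/8$. Restrict to this combination. It is divided into at most $\kappa^2$ *boxes*, one for each row and column. The boxes of probability at least $1/(16\kappa^2)$ have total probability at least $1/16$, while each row and each column has probability at most $1/\kappa$. By Kőnig's theorem, $\kappa/16=K^2$ of these boxes lie in distinct rows and columns. By the Erdős–Szekeres theorem, $K$ of them form a monotone sequence.

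*Select* each query in these $K$ boxes with a probability that depends only on its box, so that each box contributes exactly $1/(16\kappa^2)$. The *part* $A\in\{0,\dots,K-1\}$ of a selected query is the position of its box in the sequence. Overall, a query is selected with probability at least $c_0$.

The *label* $\lambda$ of $\gamma$ records the two sides, the direction of monotonicity, and $K+1$ separators of each kind that delimit the $K$ boxes. There are at most $k^{4K+5}\le r^\eta$ labels. Given the label, the part is a function of the route.

From now on, all probabilities are conditional on selection. Given $\gamma$, the part is uniform. For the sign vector $\sigma$ of any $r^3$ tests,
$$H(A\mid\gamma,\sigma)\ge\log K-1. \tag{2}$$
To see this, note that selection and part depend only on $\gamma$, $b$, and an independent coin. By (1), their mutual information with $\sigma$ given $\gamma$ is below $c_0$ under $\mu$. Conditioning on selection multiplies this bound by at most $1/c_0$.

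**Choosing the lists.** Let $\nu_0,\dots,\nu_h$ be the path of the query in the partition tree. For each kind of item $X$ and each label $\lambda$, put an item $x$ on the list of a leaf $\nu$ if

1. $\Pr[\nu_h=\nu\mid\lambda,X=x]\ge B^{-h(1/2+2\eta)}$, or
2. $\Pr[X=x\mid\lambda,\nu']\ge r/N$ for some node $\nu'$ on the path from the root to $\nu$, including $\nu$.

For each $X$ and $\lambda$, rule 1 lists an item at most $Br^{1+4\eta}$ times, and rule 2 adds at most $(h+1)N/r$ items to a list. The total length is therefore at most $Nr^{1+6\eta}$.

Let $\mathcal U$ be the event that neither rule, applied with the label of the query, lists its item $X$ at its leaf. We claim that $\Pr[\mathcal U]\le1/4$. There are at most two kinds of item, so the claim proves the lemma. Suppose that it fails. We construct an $M$-core for $X$.

**Finding independence.** Put
$$z_j=-\log_B\Pr[\nu_{j+1}\mid\lambda,\nu_j,X],$$
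evaluated at the data of the random query. On $\mathcal U$ we have $\sum_jz_j>h(\frac12+2\eta)$. So some level $j$ satisfies
$$\mathbb E[z_j\mathbf 1_{\mathcal U}]\ge(\tfrac12+2\eta)\Pr[\mathcal U].$$
A node has at most $C_0B$ children, so $\Pr[z_j>y]\le C_0B^{1-y}$, and hence $\mathbb E\max(z_j-2,0)=O(1/B)$. It follows that the event
$$\mathcal U'=\mathcal U\cap\{z_j\ge\tfrac12+\eta\}$$
has probability at least $\eta/10$.

Write $\nu=\nu_j$ and $\omega=\nu_{j+1}$. On $\mathcal U$, the child $\omega$ is not a singleton, since otherwise rule 2 would apply. Given $(\lambda,\nu,X)$, let $w(\omega')$ be the conditional probability of $\mathcal U'\cap\{\omega=\omega'\}$. By the definition of $\mathcal U'$, we have $w(\omega')\le B^{-1/2-\eta}$.

For a query in $\mathcal U'$, draw $y$ uniformly from $(0,w(\omega))$ and put
$$\Omega=\{\omega':w(\omega')>y\}.$$
Given $(\lambda,\nu,X)$, the pair $(\omega,y)$ has constant density on $\{y<w(\omega)\}$. So, given also $\mathcal U'$ and $\Omega$, the child $\omega$ is uniform on $\Omega$. Moreover, the outcomes with $|\Omega|<M\sqrt B$ have probability at most $MB^{-\eta}\le\eta/20$. Let $\mathcal E$ be the rest of $\mathcal U'$. Then $\Pr[\mathcal E]\ge\eta/20$.

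**Finding unpredictability.** Write $A$ in base 100, with digits $A_1,\dots,A_J$ starting from the most significant. A *context* of level $l$ is a value of
$$\zeta_l=(\lambda,\nu,\Omega,A_1,\dots,A_{l-1}).$$
Its *defect* is the maximum of
$$\log100-H(A_l\mid\mathcal E,\zeta_l,\omega,\sigma)$$
over the sign vectors $\sigma$ of $M$ tests, where $\zeta_l$ is fixed to the given value. Choose maximizing tests for every context. There are $O(r^{2+2\eta})$ contexts, so we choose fewer than $r^3$ tests in total. Let $Y$ consist of $\gamma$ and all their signs. Then $Y$ determines $\lambda$, $\nu$, and $\omega$.

By (2),
$$\log K-1\le H(A\mid Y)\le 1+\Pr[\mathcal E]\,H(A\mid Y,\mathcal E)+(1-\Pr[\mathcal E])\log K .$$
Hence $H(A\mid Y,\mathcal E)\ge\log K-40/\eta$. Revealing $\Omega$ as well costs at most $C_0B$ bits. By the chain rule, the expected defects of the $J$ levels, given $\mathcal E$, sum to at most $40/\eta+C_0B$. So at some level the expected defect is at most $1/(2M^2)$.

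At this level, the contexts of defect at most $1/M^2$ carry at least half of $\mathcal E$, and thus probability at least $\eta/40$. Each pair $(\lambda,\nu)$ has at most $2^{C_0B}K$ contexts. Therefore some context $\zeta$ of defect at most $1/M^2$ satisfies
$$\Pr[\mathcal E,\zeta\mid\lambda,\nu]\ge c_1:=\frac{\eta}{80\cdot2^{C_0B}K}.$$

**The core.** Condition on $\mathcal E$ and $\zeta$, and take the index $i=A_l+1$. We check the four conditions.

- (C1) follows from Lemma 6, applied at each end to the 101 separators of $\lambda$ that delimit the 100 values of the index.
- (C2) holds by the construction of $\Omega$, because the digits of $A$ are functions of $\lambda$ and $X$.
- For (C3), rule 2 fails on $\mathcal E$, so each item has probability at most $r/(c_1N)$. In a large route instance this is at most $1/(c_1r)$. A heavy piece instance has at most $N/r^2$ routes, and a point lies in at most one wedge of the relevant kind per route. The bound is again $1/(c_1r)$, which is at most $1/M$ for large $n$.
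- (C4) follows from the bound on the defect and Pinsker's inequality.

This contradicts Lemma 8, 9, or 10, and proves the claim. ∎

### 6.2 Serving every query

*Proof of Lemma 5.* **One partition tree.** For a fixed partition tree, Lemmas 11 and 7 give $L=O(\log n)$ filters such that every query of $\mathcal Q$ is served by at least $c_0L/4$ of them. Combine their tests, and merge their lists at each leaf. The total length of the merged lists is at most $\frac14Nr^{1+7\eta}$.

For a combined sign vector, the filters choose a multiset of at most $(2\kappa+2)L$ blocks. If the items of a query are not on its merged list, then a constant fraction of this multiset catches the query. The blocks that catch a query form a range of constant complexity, defined by $u$ and $v$. By sampling, $O(1)$ of the blocks suffice to catch all such queries with this sign vector.

Call a leaf *good* if its list has at most $Nr^{-1+7\eta}$ items. We make each singleton leaf good by listing only the items of its query. At most $r^2/4$ leaves are not good.

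**Several partition trees.** Given a distribution on $\mathcal Q$, take a tree whose non-singleton leaves have probability at most $r^{-2}$, and equip it as above. The query then lies in a good leaf with probability at least $3/4$. By Lemma 7, there are $O(\log n)$ equipped trees such that every query of $\mathcal Q$ lies in a good leaf of at least one of them.

Take all their tests, which number at most $r^4$. For each sign vector, pick one tree in which the leaf is good. Assign the list of that leaf, together with the sets and vertices of the $O(1)$ blocks chosen for that tree. This has the required property for every query in $\mathcal Q$.

The subsets $I_j$ are the sets of the blocks and the lists of the good leaves. Each is smaller than $I$ by a factor of at least $k=n^{\Omega(1)}$. Furthermore,
$$\sum_j\frac{|I_j|^a}{N^a}=O\!\left(k^{2-a}+r^{2+\eta-(1-7\eta)a}\log n\right)\le1,$$
because both exponents are negative.

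**All generic queries.** Apart from a subset of an algebraic hypersurface, the queries held by $I$ form an open set on which the triple is locally constant. Choose a dense sequence $q_1,q_2,\ldots$ in general position in this set. For each $m$, apply the construction to $\mathcal Q=\{q_1,\dots,q_m\}$, and scale the coefficient vector of each test to unit length.

There are only finitely many possibilities for the subsets and for the table of assignments. Pass to a subsequence on which these are constant and each test converges. The limit tests are nonzero.

Let $q$ be a point of the open set at which no limit test vanishes. Some $q_j$ has the same triple and the same limit signs as $q$. For large $m$ in the subsequence, $q_j$ also has these signs under the $m$-th set of tests. So the table entry for these signs contains a subset with the items of $q_j$, or the first or last vertex of its route. The same entry works for $q$. ∎

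## 7 A two-point shortest path data structure

**Route instances.** If a route instance is large, we apply Lemma 5, store a point location structure for its tests, and recurse on the subsets. Otherwise we store a point location structure for the $O(r^4)$ comparisons between its functions $F_b$, and report the first vertex of the best route.

The recursion has constant depth. At each depth, the $a$-th powers of the sizes sum to at most $N^a$. So an instance of size $N$ produces $O(N^a)$ nodes, and a query reaches $O(1)$ of them.

**Piece instances.** In a piece instance of size $N$, call a route *light* if it has at most $r^2$ pieces in the instance. The pieces of the other routes form a heavy instance. We apply Lemma 5 to it and recurse on the resulting piece instances.

The light routes have $N'\le r^2N$ triples $(b,R,W)$ with both pieces in the instance. We store these triples in a two-level cutting tree, as in [4]. The first level takes a cutting with parameter $r$ of the regions $R$. Each of its $O(r^2)$ cells stores the triples whose region contains the cell, and recurses on those whose region has a boundary that crosses the cell. On each stored set, the second level does the same with the regions $W$. The routes of each set stored at the second level form a route instance.

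A query visits the heavy part and the cutting tree. The cutting tree has constant depth. It yields $O(1)$ sets, whose union consists of the triples with $s\in R$ and $t\in W$. Every route in these sets satisfies $F_b(q)\ge d(s,t)$. So if the triple of a generic query $q$ is among them, one of these route instances holds $q$.

**Space usage.** One step of a cutting tree replaces a set by $O(r^2)$ sets that are $r$ times smaller. Since $a>2$, this does not increase the sum of the $a$-th powers of the sizes. Storing sets at the cells costs a factor $O(r^2)$ for each of the two levels. Thus a cutting tree and its route instances have $O(r^4N'^a)$ nodes.

Summing over the recursion, a piece instance of size $N$ produces $N^ar^{O(1)}$ nodes. Each node stores a point location structure and a table of size $r^{O(1)}$. The exponents of $r$ are absolute constants. We start with all $O(n^2)$ pieces, so the space is $O(n^{4+40\eta+O(\delta)})$. This is $O(n^{4+\varepsilon})$ for small enough $\eta$ and $\delta$.

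**Querying.** A generic query reaches $O(1)$ nodes and spends $O(\log n)$ time at each. It collects $O(1)$ vertices, one of which lies on a shortest path. We return the least value of $d(s,w)+d(w,t)$ over these vertices $w$.

For an arbitrary query, we locate $s$ and $t$ in a triangulation of $P$ and perturb them symbolically into the interiors of their triangles, using four infinitesimals of different orders. Each sign can still be evaluated in constant time. The vertices that we collect are then those collected by a sequence of generic queries converging to $(s,t)$. These pairs are eventually not mutually visible, because visibility is a closed condition. One collected vertex lies on a shortest path for infinitely many of them. By the continuity of $d$, it lies on a shortest path for $(s,t)$.

This proves Theorem 1. ∎

The search structure is an algebraic search tree. The polynomial of a node is the product of its tests, which has degree $r^{O(1)}$, and the reported vertices are the leaves. For small $\delta$, the tree has degree $O(n^\varepsilon)$, cost $O(1)$, and size $O(n^{4+\varepsilon})$.

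## 8 Space-time trade-off

Each route has $O(n)$ pieces. For $1\le\ell\le n$, we can therefore divide the routes into $O(\ell)$ groups with $O(n^2/\ell)$ pieces each. Build the structure of Section 7 for the pieces of each group, and query all of these structures. One of the groups holds the query. The total space is
$$\ell\,(n^2/\ell)^ar^{O(1)}=O(n^{4+\varepsilon}/\ell),$$
and the query time is $O(\ell\log n)$. This proves Theorem 2. ∎

## 9 Lower Bounds

We now prove Theorem 3. The notation in this section is independent of that in Sections 3 to 8. We describe a family of domains $P_\theta$ and show that the bound holds for all small enough $\theta>0$. Error terms in $\theta$ may depend on $n$.

**Construction.** Start with the rectangle $[-3n,3n+5]\times[-1,1]$. Remove two walls, at $1<x<2$ and $3<x<4$, and cut $n$ channels through each wall.

The centre line of channel $j$ is horizontal at height $\theta j$, except for a symmetric tent of height $\theta/4$ and half-width $1/(16g_j)$, where $g_j=n^2-j^2/2$. Its length is $1+\theta^2g_j+O(\theta^4)$. The channel consists of the points of the wall within vertical distance $\theta^3$ of the centre line. For small $\theta$, the channels are disjoint and no segment passes through one. The domain has $O(n)$ vertices.

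For $(\alpha,\beta)$ in the rectangle $\Pi=(\frac1{2n},2n)\times(-2n,2n)$, consider the query
$$s=\Big(1-\frac1\alpha,\ -\frac{\theta\beta}{\alpha}\Big),\qquad t=(4+\alpha,\ \theta\beta).$$

**Lemma 12.** *Suppose that a unique pair $(i,j)\in\{1,\dots,n\}^2$ minimizes $|j-\alpha i-\beta|$. For small $\theta$, every shortest path for this query contains only vertices of left channel $i$ and right channel $j$. This remains true if the query is moved by at most $\theta^3$.*

*Proof.* A shortest path passes through one channel in each wall, and is straight in the three convex rooms. Up to $O(\theta^3)$, the best path through channels $i$ and $j$ has length
$$3+\alpha+\frac1\alpha+\theta^2\left(\frac{(\alpha i+\beta)^2}{2\alpha}+g_i+\frac{(i-j)^2}2+g_j+\frac{(j-\beta)^2}{2\alpha}\right).$$
The expression in the large parentheses equals
$$2n^2+\frac{\beta^2+(j-\alpha i-\beta)^2}{2\alpha}.$$
For small $\theta$, the minimizing pair therefore gives a strictly shorter path than any other pair. ∎

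**Passing to the limit.** Suppose that, along a sequence $\theta\to0$, each $P_\theta$ has a search tree of degree $D$, cost $Q$, and size at most $S$. For each $\theta$, take the product of all node polynomials and the polynomial that defines the non-generic queries. Translate the surface of queries by at most $\theta^3$ so that this product does not vanish identically on it.

After substitution and multiplication by $\alpha^D$, each node polynomial becomes a nonzero polynomial of degree at most $2D$ in $(\alpha,\beta)$. Scale its coefficient vector to unit length. Pass to a subsequence on which the tree and its labels are constant and the polynomial of each internal node $x$ converges to a nonzero polynomial $f_x$.

Two points in the same component of $\Pi\cap\{f_x\ne0\}$ are joined by a compact path on which $f_x\neq 0$. For small $\theta$, they are therefore sent to the same children of $x$. There are finitely many components, so on a further subsequence these sets of children are eventually constant. We obtain a search tree on $\Pi$ with polynomials $f_x$.

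Call a point of $\Pi$ *typical* if no $f_x$ vanishes there, its minimizing pair $(i,j)$ is unique, and its query is generic for every $\theta$ in the sequence. This excludes countably many curves, so typical points are dense. By Lemma 12, a typical point reaches at most $Q$ nodes, including a leaf labelled with a vertex of left channel $i$ or right channel $j$. Delete all nodes that no typical point reaches. Every remaining node has fewer than $Q$ proper ancestors.

**Rich points.** Put $k=2Q^2+1$. A point $p=(\alpha,\beta)\in\Pi$ is *rich* if the line $y=\alpha x+\beta$ contains at least $k$ points of the grid $\{1,\dots,n\}^2$.

There are $\Omega(n^4/k^3)$ rich points. Indeed, take $\alpha=e/e'$ with coprime $1\le e,e'\le n/(2k)$, and let the line pass through a grid point $(i_0,j_0)$ with $i_0\le e'$ and $j_0\le n/2$. These lines are distinct, and each contains the points $(i_0+le',\,j_0+le)$ for $0\le l<k$. The assumption $Q\le\sqrt n/3$ ensures that $n/(2k)\geq1$.

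Let $p$ be rich, and let $(i,j)$ be a grid point on its line. For small $\rho>0$, this pair is the unique minimizer at and near $p+\rho(1,-i)$. Different grid points on the line differ in both coordinates, so they use different channels. Hence the typical points in any neighbourhood of $p$ together reach at least $k$ leaves.

**Counting.** Call a point *special* if it is a singular point of the square-free part of $f_xf_y$, for some internal node $x$ and some ancestor $y$ of $x$, where $y=x$ is allowed. A square-free plane curve of degree at most $4D$ has at most $16D^2$ singular points. So there are at most $16D^2QS$ special points. We claim that every rich point is special.

Suppose that a rich point $p$ is not special. Consider the nodes that a typical point near $p$ reaches without first passing through a node whose polynomial vanishes at $p$. They are the same for all such points, so there are at most $Q$ of them.

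Let $x$ be one of these nodes with $f_x(p)=0$. Since $p$ is not special, the zero set of $f_x$ near $p$ is a single smooth arc. For the same reason, every descendant of $x$ whose polynomial vanishes at $p$ has this same arc as its zero set near $p$. Thus all typical points near $p$ on one side of the arc reach the same nodes below $x$. The two sides together reach at most $2Q$ nodes below $x$.

In total, the typical points near $p$ reach at most $2Q^2<k$ leaves. This contradiction proves the claim. Therefore
$$16D^2QS=\Omega(n^4/Q^6),$$
which gives $S=\Omega\big(n^4/(D^2Q^7)\big)$. A smaller size is thus impossible for all sufficiently small $\theta$. This proves Theorem 3. ∎

## References

1. P. K. Agarwal and J. Matoušek. On range searching with semialgebraic sets. *Discrete Comput. Geom.* 11, 1994.
2. N. Alon and D. J. Kleitman. Piercing convex sets and the Hadwiger–Debrunner $(p,q)$-problem. *Adv. Math.* 96, 1992.
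3. S. W. Bae and Y. Okamoto. Querying two boundary points for shortest paths in a polygonal domain. *Comput. Geom.* 45, 2012.
4. S. de Berg, T. Miltzow, and F. Staals. Towards space efficient two-point shortest path queries in a polygonal domain. *SoCG*, 2024. arXiv:2303.00666.
5. B. Chazelle, H. Edelsbrunner, L. J. Guibas, and M. Sharir. A singly exponential stratification scheme for real semi-algebraic varieties and its applications. *Theoret. Comput. Sci.* 84, 1991.
6. Y.-J. Chiang and J. S. B. Mitchell. Two-point Euclidean shortest path queries in the plane. *SODA*, 1999.
7. J. Erickson. Space-time tradeoffs for emptiness queries. *SIAM J. Comput.* 29, 2000.
8. P. Gawrychowski, S. Mozes, O. Weimann, and C. Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. *SODA*, 2018.
9. L. J. Guibas and J. Hershberger. Optimal shortest path queries in a simple polygon. *J. Comput. Syst. Sci.* 39, 1989.
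10. H. Guo, A. Maheshwari, and J.-R. Sack. Shortest path queries in polygonal domains. *AAIM*, 2008.
11. L. Guth and N. H. Katz. On the Erdős distinct distances problem in the plane. *Ann. of Math.* 181, 2015.
12. J. Hershberger and S. Suri. An optimal algorithm for Euclidean shortest paths in the plane. *SIAM J. Comput.* 28, 1999.
13. J. Matoušek. *Lectures on Discrete Geometry.* Springer, 2002.
14. M. Pocchiola and G. Vegter. The visibility complex. *Int. J. Comput. Geom. Appl.* 6, 1996.
15. J. Solymosi and T. Tao. An incidence theorem in higher dimensions. *Discrete Comput. Geom.* 48, 2012.
16. M. Talagrand. Sharper bounds for Gaussian and empirical processes. *Ann. Probab.* 22, 1994.
17. T. Tao. Szemerédi's regularity lemma revisited. *Contrib. Discrete Math.* 1, 2006.
18. H. Wang. Shortest path map equivalence decompositions and applications. *ESA*, 2026. arXiv:2607.03416.
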